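# Online Multi-Level Acknowledgement is $O((\log\log\log m)^2)$-Competitive

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the extension of the dynamic acknowledgement problem to trees, known as multi-level aggregation. Requests arrive over time at the nodes of a weighted rooted tree. They are served by transmitting subtrees that contain the root, and the objective is the total transmitted weight plus the total delay. Whether a constant competitive ratio is possible is a long-standing question. Even for linear delays, the best published ratios are linear in the depth, or logarithmic in the number of nodes or the number $m$ of requests.

We prove that, for linear delays, every tree admits a randomized $O((\log\log\log m)^2)$-competitive algorithm. The same holds for any common delay function of polynomial growth. For arbitrary delay functions or deadlines on $T$ time steps, we obtain the ratio $O((\log\log T)^2)$. Neither bound depends on the tree. The main ingredient is an approximate quantile that is monotone under stochastic dominance and rarely reaches a new maximum as information is revealed.

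## 1 Introduction

When a server multicasts packets to many clients, their acknowledgements travel back along a tree. Acknowledgements that cross a link together pay for it only once. Holding them back therefore saves communication, but it also delays the feedback. Each link faces this trade-off, and its decisions are tied to those of all the links above it.

The *multi-level aggregation problem* (MLAP) [4] models this situation. Requests arrive online at the nodes of a weighted rooted tree. A *service* transmits a subtree containing the root, pays its weight, and satisfies all outstanding requests in it. As in the dynamic acknowledgement problem [10], an outstanding request costs $1/d$ per unit of time.

A tree with one node gives exactly the dynamic acknowledgement problem. Its optimal competitive ratio is $2$ for deterministic algorithms [10] and $e/(e-1)$ for randomized ones [13, 19]. Constant ratios are also known for depth two [7] and for paths [5]. No constant ratio is known for general trees.

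### 1.1 The Need for a Better Robust Algorithm

Im, Moseley, Xu and Zhang [11] gave an acknowledgement algorithm with predictions whose cost is at most
$$\min\{(1+\epsilon)\mathrm{OPT}+O(\epsilon^{-2})\eta,\ (c^*+\epsilon)\mathrm{OPT}\}.$$
Here $\eta$ is the prediction error and $c^*$ is the best ratio without predictions. They suggested carrying such guarantees over to other problems with temporal inputs.

On trees, the value of $c^*$ is itself the central open question. For depth $D$, the upper bound has gone from $O(D^42^D)$ [4] to $O(D^2)$ [2] and recently to $2D$ [1]. Ratios $O(\log n)$ for $n$ nodes [3] and $O(\log m)$ for $m$ requests [9] are also known. The lower bounds are constants [4, 16]. To our knowledge, no asymptotically better upper bound in these parameters has been published, even for linear delays and with randomization.

### 1.2 Challenges in Coordinating the Levels

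A node that is being served must decide how far ahead to look, that is, which non-urgent requests to take along. We call this choice its *horizon*. If the horizon is too long, the node keeps paying for new requests that could have waited. If it is too short, the node keeps paying for old ones.

Horizons must also be consistent. When a parent extends its horizon beyond that of a child, the child may have to be served again. The child can protect itself with a safety margin, but its own children then need a further margin. These margins accumulate with the depth.

One way to avoid margins is to let every node apply the same monotone rule. For example, each node could use a fixed quantile of the predicted time of its next optimal service. However, an exact quantile can move whenever the prediction changes slightly, and each move may cost a service. We need a rule that is both monotone and stable.

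### 1.3 Our Contributions

1. We give an approximate quantile with both properties (Section 2.3).
2. We use it to obtain the ratio $O((\log\log M)^2)$ on every tree when deadlines come from $M$ nested grids (Section 3).
3. We reduce MLAP with linear or polynomial delays to this setting, using a logarithmic number of grids (Section 4).
4. We derive bounds for arbitrary delays and for algorithms with predictions (Section 5).

A function $c:[0,\infty)\to[0,\infty)$ is *$\kappa$-doubling* if it is an increasing bijection and $c(2x)\le\kappa c(x)$ for all $x$. Linear delay is $2$-doubling, and $x^p$ is $2^p$-doubling for every $p>0$. Our main result is the following.

**Theorem 1.** *Suppose that a request waiting for time $x$ pays $c(x)$, where $c$ is $\kappa$-doubling.*

*(a) On every weighted tree there is a randomized online algorithm whose expected cost on any input with $m$ requests is at most*
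$$O\big(\kappa^3(\log\log\log m)^2\big)\cdot\mathrm{OPT}.$$
*The algorithm does not know $m$.*

*(b) Suppose that time is integral, $c(x)=x/d$, and every root path has weight at most $\Delta$. Then there is a randomized $O((\log\log\log(d\Delta))^2)$-competitive algorithm, for any number of requests and nodes.*

Part (b) covers the model of [11] on a tree of unit-cost links, where the ratio is $O((\log\log\log(dD))^2)$. Without assumptions on the delays, we lose one logarithm.

**Theorem 2.** *Suppose that there are $T$ time steps and each request arrives with its own nondecreasing delay function, possibly a hard deadline. On every weighted tree there is a randomized $O((\log\log T)^2)$-competitive algorithm.*

By the minimax theorem, it suffices to handle inputs drawn from a known but arbitrary distribution. Each node can then compute the conditional distribution of its next optimal service, and we let its horizon be our quantile of this distribution. Monotonicity makes the horizons consistent across all levels. Stability lets us compare the number of services of each node with the optimum's number at the same node, so no cost is passed between levels.

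These results do not settle whether a constant ratio is possible. They hold against an oblivious adversary. They are also information-theoretic: the algorithms come from a minimax argument, and we do not claim polynomial running time.

### 1.4 Other Related Work

Khanna, Naor and Raz [15] studied a variant of acknowledgement on trees and obtained a ratio logarithmic in the tree's weight. For deadlines, there are ratios linear in the depth [6] and in the caterpillar dimension [20]. For Poisson arrivals, a constant ratio of expectations is known [18].

Kesselheim, Molinaro, Patton and Singla [14] design online algorithms by applying the minimax theorem and following the posterior of the offline optimum. We use the same viewpoint. Their approach matches the posterior with a fractional solution, whereas we extract an integral horizon from it.

Our quantile borrows an idea from differentially private interior-point algorithms [8, 12], which search a dyadic tree and then work with its set of levels. We additionally need exact monotonicity, and stability along a sequence of posteriors. The two shifted grids in Section 4 are the standard one-third trick from harmonic analysis.

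## 2 Preliminaries & Stable Quantiles

### 2.1 Notations

Each node $v$ of the finite rooted tree has a weight $w_v\ge0$, which represents the link above it. Let $P(v)$ be the weight of the path from the root to $v$, including both ends. A service is a subtree containing the root, or the empty set. A request arriving at node $v$ at time $a$ is served by the first service containing $v$ at a time $s\ge a$. Inside asymptotic bounds, $\log x$ means $\max\{1,\log_2x\}$.

Most of the work concerns the following auxiliary problem.

**Definition 3 (Grid instance).** Fix a weighted tree, time steps $[T]=\{1,\dots,T\}$, and sets
$$[T]\supseteq G_1\supseteq\dots\supseteq G_M\ni T.$$
Let $e_i(t)=\min\{x\in G_i:x\ge t\}$. A *grid instance* is a finite collection of *items*. An item is revealed at its arrival step $a$. It has a node $v$, a *label* $i\in[M]$ and a finite penalty $\pi\ge0$, and its *deadline* is $e_i(a)$. It is *missed* if no service in $[a,e_i(a)]$ contains $v$. The objective is the weight of all services plus the penalties of the missed items.

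The value $e_i(t)$ is nondecreasing in both $i$ and $t$. Moreover, $e_i(t)=e_i(a)$ whenever $a\le t\le e_i(a)$.

### 2.2 Basic Properties

**Proposition 4.** *Fix the tree and the grids. Suppose that for every finitely supported distribution over instances, some deterministic online algorithm satisfies $\mathbb E[\mathrm{ALG}]\le\rho\,\mathbb E[\mathrm{OPT}]$. Then some randomized online algorithm has expected cost at most $\rho\,\mathrm{OPT}$ on every instance.*

*Proof.* On a finite family of instances there are finitely many deterministic algorithms. The minimax theorem with payoff $\mathrm{ALG}-\rho\,\mathrm{OPT}$ gives a randomized algorithm that works for this family.

A randomized algorithm can be described by a distribution over services for each history of arrivals and past services. These descriptions form a product of simplices, which is compact. The expected cost on one instance is a polynomial in finitely many coordinates, so each instance imposes a closed constraint. Every finite set of these constraints is satisfiable, and hence so is the whole set. ∎

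Given a distribution, let $\Pr_t$ denote probability conditioned on all arrivals up to and including step $t$. We will repeatedly use the following observation.

**Observation 5.** *Suppose that at certain steps $t$ we name an event $E_t$ with $\Pr_t[E_t]\ge p$. Suppose that both the decision to name it and the event are determined by the arrivals up to $t$. Then the expected number of named events is at most $1/p$ times the expected number of named events that occur.*

*Proof.* For each $t$ we have $\Pr[E_t\text{ is named and occurs}]\ge p\Pr[E_t\text{ is named}]$. Sum over $t$. ∎

### 2.3 The Stable Quantile

A *profile* is a nondecreasing function $F:\mathbb Z_{\ge0}\to[0,1]$ with $F(0)=0$ and $F(i)=1$ for $i>M$. Equivalently, $F(i)=\Pr[X<i]$ for a random variable $X\in\{0,\dots,M\}$.

Let $g=g(M)$ be the least positive integer such that $M<2^\ell$, where $\ell=2^g-1$. Thus $g=O(\log\log M)$. We call $0,\dots,\ell$ *levels*. The *rank* $\mathrm{rk}(j)$ of level $j$ is the largest $r$ such that $2^r$ divides $j+1$. We use two immediate facts.

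- Distinct levels of rank $r$ differ by at least $2^{r+1}$.
- If $j<\ell$ has rank $r$, then $r<g$, and $j+2^r$ is a level of rank greater than $r$.

Define the *tolerance* of level $j$ by
$$\omega_j=\frac1{10}+\delta\cdot\mathrm{rk}(j),\qquad\text{where }\delta=\frac1{10g}.$$
Thus $1/10\le\omega_j\le1/5$.

Given a profile $F$, let $q$ be the integer with $F(q)\le1/4<F(q+1)$. Let $[L_j,R_j)$ be the dyadic interval of length $2^j$ containing $q$. That is, $L_j=2^j\lfloor q/2^j\rfloor$ and $R_j=L_j+2^j$. At every level, $F(L_j)\le1/4<F(R_j)$.

> **Algorithm 1. The stable quantile $b(F)$**
>
> For $j=\ell,\ell-1,\dots,0$:
>
> 1. If $F(L_j)\ge1/4-\omega_j$, return $L_j$ (a *left stop*).
> 2. If $F(R_j)\le1/4+\omega_j$, return $R_j$ (a *right stop*).
>
> If there was no stop, return $q$.

There is never a stop at level $\ell$, since $F(L_\ell)=0$ and $F(R_\ell)=1$.

**Lemma 6 (Accuracy and monotonicity).** *Every profile satisfies $F(b(F))\le1/2$ and $F(b(F)+1)>0$. If $F'\ge F$ pointwise, then $b(F')\le b(F)$.*

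*Proof.* After a stop we have $1/20\le F(b(F))\le9/20$. Without a stop, the first claim follows from the definition of $q$.

For the second claim, use primes for the run on $F'$, and note that $q'\le q$. A run that reaches level $j$ returns a point of $[L_j,R_j]$. Suppose that both runs reach level $j$ with the same interval, as they do for $j=\ell$.

If $F'$ stops left or $F$ stops right, we are done. If $F$ stops left, then so does $F'$. If $F'$ stops right, then $F$ fails the first test and passes the second, so it also stops right.

It remains to consider the case in which neither run stops. For $j=0$, both return the same point. For $j>0$, either both enter the same half and we repeat the argument, or $F'$ enters the left half and $F$ the right half. In the latter case the midpoint lies between the two outputs. ∎

The next lemma expresses stability. There is always some mass just ahead of the output. If a later output of the same type has not cleared this mass, then it has passed some other mass.

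**Lemma 7 (Stability).** *Each profile $F$ can be assigned one of $4g+1$ types and an integer $\beta(F)>b(F)$ with the following properties. Each type has constants $\lambda,\mu\in(0,1)$ with $\lambda\mu=1/(100g)$, and for profiles $F,F'$ of this type:*

1. *$F(\beta(F))-F(b(F))\ge\mu$;*
2. *if $b(F)<b(F')<\beta(F)$, then $F'(b(F'))-F'(b(F))\ge\lambda$.*

*Proof.* The type of a stop at level $j$ consists of its side, the rank of $j$, and the parity of $L_j/2^j$. Runs without a stop form one more type.

Write $b=b(F)$, $b'=b(F')$ and $\beta=\beta(F)$. When the runs stop, let $j$ and $j'$ be their levels and let $r$ be the common rank.

*No stop.* Set $\beta=q+1$, $\mu=1/10$ and $\lambda=\delta$. Property 1 holds because there was no stop at level $0$. Property 2 is vacuous.

*Left stop.* Set $\beta=R_{j+1}$, $\mu=1/10$ and $\lambda=\delta$. There was no stop at level $j+1$, so
$$F(\beta)>\tfrac14+\tfrac1{10}\ge F(b)+\mu.$$

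Suppose that $b<b'<\beta$. Then $b'$ lies strictly between $L_{j+1}$ and $R_{j+1}$, so $j'\le j$. If $j'=j$, then $b$ and $b'$ are the left ends of the two halves of this interval, and their parities differ. Hence $j'<j$.

The level $k=j'+2^r$ therefore satisfies $j'<k<j$ and has rank greater than $r$. Since $b$ is a multiple of $2^k$ and $b<b'\le q'$, we have $b\le L'_k$. The run on $F'$ did not stop at level $k$, so
$$F'(b)\le F'(L'_k)<\tfrac14-\omega_k\le\tfrac14-\omega_{j'}-\delta\le F'(b')-\lambda.$$

*Right stop.* Let $k=j+2^r$, and set $\beta=R_k$, $\mu=\delta$ and $\lambda=1/10$. There was no stop at level $k$, so
$$F(\beta)>\tfrac14+\omega_k\ge\tfrac14+\omega_j+\delta\ge F(b)+\mu.$$
In particular, $\beta>b$.

Suppose that $b<b'<\beta$. Then $b'$ lies strictly between $L_k$ and $R_k$, so $j'<k$. Since $j$ and $j'$ both have rank $r$, this gives $j'\le j$. We claim that $b\le L'_{j'+1}$.

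- If $j'<j$, then $b$ is a multiple of $2^{j'+1}$. From $b<b'=R'_{j'}$ we get $b\le L'_{j'}\le q'$, and the claim follows.
- If $j'=j$, equal parities give $b\le b'-2^{j+1}\le L'_{j+1}$.

The run on $F'$ did not stop at level $j'+1$. Hence
$$F'(b)\le F'(L'_{j'+1})<\tfrac14-\tfrac1{10}<F'(b')-\lambda.\qquad∎$$

## 3 Competitive Bound for Grid Instances

This section proves the following theorem.

**Theorem 8.** *For every weighted tree and every system of $M$ nested grids, there is a randomized online algorithm with competitive ratio*
$$\rho(M)=4+1000\,g(4g+1)=O((\log\log M)^2),\qquad g=g(M).$$

### 3.1 The Algorithm

By Proposition 4, we may assume that the instance is drawn from a known distribution with finite support. Fix an optimal solution for each instance. Let $N_v$ be the random set of steps at which this solution serves $v$. If $u$ is a descendant of $v$, then $N_u\subseteq N_v$.

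Let $\sigma_v(t)$ be the first element of $N_v$ strictly after $t$, or $\infty$ if there is none. Define
$$X_v(t)=\big|\{i\in[M]:e_i(t)<\sigma_v(t)\}\big|,\qquad F_v^t(i)=\Pr\nolimits_t[X_v(t)<i].$$
Then $F_v^t$ is a profile known to the algorithm at step $t$, and
$$F_v^t(i)=\Pr\nolimits_t[\sigma_v(t)\le e_i(t)]\qquad\text{for }i\in[M].\tag{1}$$

The *horizon* of $v$ is the integer $h_v(t)=b(F_v^t)$. If $u$ is a descendant of $v$, then $F_v^t\ge F_u^t$, and Lemma 6 gives
$$h_v(t)\le h_u(t).\tag{2}$$

Consider an item at node $u$ with arrival $a$ and deadline $z$. It is *live* at step $t\in[a,z]$ if
$$\Pr\nolimits_s[N_u\cap[a,z]\ne\emptyset]\ge3/4\qquad\text{for all }s\in[a,t].$$
It is *ripe for $v$* at step $t$ if it is live, $u$ lies in the subtree rooted at $v$, and its label is at most $h_v(t)$. Neither notion depends on whether the algorithm has already served the item.

> **Algorithm 2. Horizon-based algorithm**
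>
> Initially no node is flagged. At each step $t$:
>
> 1. Node $v$ has a *restart* if some item that is ripe for $v$ arrived strictly after the previous restart of $v$. Before the first restart, any ripe item qualifies.
> 2. Otherwise, $v$ has a *record* if it has had a restart, the latest at step $s$, and $h_v(t)>h_v(t')$ for all $t'\in[s,t)$.
> 3. Flag every node that has a restart or a record.
> 4. Serve all nodes whose entire root path is flagged, and remove their flags.

### 3.2 Analysis

Theorem 8 follows from three lemmas. The first bounds the penalties, and the other two bound the number of flags.

**Lemma 9.** *The expected penalty of Algorithm 2 is at most four times that of the optimum.*

*Proof.* We first show that an item that is live at its deadline is not missed. Let it have arrival $a$, deadline $z$ and label $i$. Let $v_0,\dots,v_k$ be the path from the root to its node.

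Since $e_i(z)=z$, equation (1) gives $F_{v_j}^z(i)=0$. By Lemma 6, $h_{v_j}(z)\ge i$. Let $\tau_j$ be the first step in $[a,z]$ at which the horizon of $v_j$ is at least $i$. By (2),
$$\tau_k\le\dots\le\tau_0.$$

Node $v_j$ is flagged at step $\tau_j$. Indeed, the item is then ripe for $v_j$. If there is no restart, the latest restart of $v_j$ was at a step $s\ge a$. The horizon was below $i$ throughout $[s,\tau_j)$, so there is a record.

The root is therefore served at step $\tau_0$. Suppose that $v_j$ is served at a step $s_j\in[\tau_j,z]$. Node $v_{j+1}$ is flagged at step $\tau_{j+1}\le s_j$ and keeps its flag until it is served. So it is served at some step in $[\tau_{j+1},s_j]$. By induction, $v_k$ is served within $[a,z]$.

Thus every missed item has a first step $s\in[a,z]$ at which it is not live. At that step, the optimum misses it with conditional probability greater than $1/4$. The set of items that fail at step $s$, and their penalties, are determined by the arrivals up to $s$. Taking expectations and summing over $s$ proves the lemma. ∎

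**Lemma 10.** *The expected number of restarts of $v$ is at most $4\,\mathbb E|N_v|$.*

*Proof.* Consider a restart at step $t$. Let $s$ be the step of the previous restart, or $0$ if there is none. Some item ripe for $v$ has arrival $a>s$, deadline $z=e_i(t)$ and label $i\le h_v(t)$.

The item is live and lies in the subtree of $v$, so $\Pr_t[N_v\cap[a,z]\neq\emptyset]\ge3/4$. On the other hand, (1) and Lemma 6 give
$$\Pr\nolimits_t[N_v\cap(t,z]\ne\emptyset]=F_v^t(i)\le F_v^t(h_v(t))\le1/2.$$
Hence $\Pr_t[N_v\cap(s,t]\ne\emptyset]\ge1/4$.

The intervals $(s,t]$ of different restarts are disjoint, so at most $|N_v|$ of these events occur. Observation 5 completes the proof. ∎

**Lemma 11.** *The expected number of records of $v$ is at most $1000\,g(4g+1)\,\mathbb E|N_v|$.*

We first use this lemma to finish the theorem.

*Proof of Theorem 8.* Each service of $v$ removes a flag. By Lemmas 10 and 11, the expected service cost is at most $\rho(M)\sum_vw_v\,\mathbb E|N_v|$. Together with Lemma 9, this gives $\mathbb E[\mathrm{ALG}]\le\rho(M)\,\mathbb E[\mathrm{OPT}]$. Now apply Proposition 4. ∎

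*Proof of Lemma 11.* We omit the subscript $v$. A *phase* begins at a restart and lasts until just before the next one, or until step $T$. Divide the phases into *segments* by also starting a new segment at every step in $N$. By Lemma 10, the number $Z$ of segments satisfies
$$\mathbb E[Z]\le5\,\mathbb E|N|.$$

Within a segment, $\sigma(t)$ is constant. Since each $e_i(t)$ is nondecreasing in $t$, the value $X(t)$ is nonincreasing there. This gives the following fact.

> $(*)$ Suppose that intervals $J_t$ are attached to some steps of a segment, each entirely to the right of the earlier ones. Then $X(t)\in J_t$ for at most one of these steps.

Fix a type from Lemma 7, with constants $\lambda$ and $\mu$. Consider only the records at steps $t$ for which $F^t$ has this type, and let $Y$ be their number. The *predecessor* of such a record is the previous such record in the same phase, if there is one.

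Call a record at step $t$ *short* if it has a predecessor, at step $t'$, and $h(t)<\beta(F^{t'})$. Let $Y_{\rm short}$ be the number of short records.

To each short record attach $J_t=[h(t'),h(t))$. By property 2 of Lemma 7,
$$\Pr\nolimits_t[X(t)\in J_t]=F^t(h(t))-F^t(h(t'))\ge\lambda.$$
Record values increase within a phase, so these intervals satisfy the hypothesis of $(*)$. At most $Z$ of the events $X(t)\in J_t$ occur. Observation 5 gives
$$\mathbb E[Y_{\rm short}]\le\mathbb E[Z]/\lambda.$$

Next, to each of the $Y$ records attach $J'_t=[h(t),\beta(F^t))$. By property 1 of Lemma 7, $\Pr_t[X(t)\in J'_t]\ge\mu$.

Subdivide the segments by starting a new piece at every short record. There are at most $Z+Y_{\rm short}$ pieces. If $t'<t$ are consecutive records of our type in one piece, then $t$ is not short, so $\beta(F^{t'})\le h(t)$. Thus $(*)$ applies within each piece. By Observation 5,
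$$\mathbb E[Y]\le\frac{\mathbb E[Z]+\mathbb E[Y_{\rm short}]}{\mu}\le\frac{2\,\mathbb E[Z]}{\lambda\mu}\le1000\,g\,\mathbb E|N|.$$
Summing over the $4g+1$ types proves the lemma. ∎

## 4 Competitive Bound for Linear and Polynomial Delays

This section proves Theorem 1. We explain the idea first and then give the details.

### 4.1 Intuition

A request whose root path has weight about $2^k$ can be served alone once its delay cost reaches $2^k$. Delay costs below $2^k/m$ are negligible even when summed over all requests. Only about $\log m$ scales of delay remain, and we create one item for each scale.

Since $c$ is doubling, the waiting time allowed by an item can be stretched by a constant factor. This lets us place its deadline on a grid of the corresponding scale. Theorem 8 then applies with $M\approx\log m$.

### 4.2 The Formal Proof

Requests at nodes with $P(v)=0$ are served immediately at no cost. Any other node, and each request at it, has *class* $k\in\mathbb Z$ if $2^k\le P(v)<2^{k+1}$.

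Let $w_v^k$ be the length of the interval
$$(P(v)-w_v,\,P(v)]\cap(2^{k-1},\,2^{k+1}].$$
Let $\mathrm{OPT}_k$ be the optimal cost of serving the class-$k$ requests under the weights $w^k$.

**Lemma 12.** *The following hold.*

1. *$\sum_k\mathrm{OPT}_k\le2\,\mathrm{OPT}$.*
2. *If there is a class-$k$ request, then $\mathrm{OPT}_k\ge2^{k-1}$.*
3. *If $S$ is a union of root paths of class-$k$ nodes, then $w(S)\le2w^k(S)$.*

*Proof.* For the first statement, use the optimal schedule for every class. Each delay is counted once, and $\sum_kw^k_v=2w_v$. The second holds because the root path of a class-$k$ node has $w^k$-weight at least $2^{k-1}$.

For the third, let $\nu(y)$ count the nodes $v\in S$ with $P(v)-w_v<y\le P(v)$. Then
$$w(S)=\int_0^{2^{k+1}}\nu(y)\,dy,\qquad w^k(S)=\int_{2^{k-1}}^{2^{k+1}}\nu(y)\,dy.$$
The nodes counted at $y$ have disjoint subtrees. For $y\le y'\le2^k$, each of these subtrees contains a node counted at $y'$. Hence $\nu$ is nondecreasing on $(0,2^k]$, and its integral over $(0,2^{k-1}]$ is at most its integral over $(2^{k-1},2^k]$. ∎

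We now define a subroutine $B(k,M)$ for a set of class-$k$ requests that arrive online. For $i\in[M]$, put
$$\pi_i=2^{k-M+i},\qquad x_i=c^{-1}(\pi_i),$$
and let $y_i$ be the integer power of two with $3x_i\le y_i<6x_i$. Consider the two systems of grids
$$G_i^0=y_i\mathbb Z,\qquad G_i^1=\tfrac13y_M+y_i\mathbb Z.$$
Each system is nested. Since $y_M/y_i$ is a power of two, the distance between $G_i^0$ and $G_i^1$ is $y_i/3\ge x_i$. Therefore every interval $[a,a+x_i)$ avoids at least one of these two grids.

For system $s\in\{0,1\}$, the points of $G_1^s$ are the time steps. The points of $G_M^s$ divide time into left-open, right-closed *blocks*. The grids restricted to one block are as in Definition 3.

> **Algorithm 3. The subroutine $B(k,M)$**
>
> 1. For each system and block, run a copy of the algorithm of Theorem 8 with weights $w^k$. Ignore its services before its first item arrives.
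> 2. When a request arrives at node $v$ at time $a$, do the following for each $i\in[M]$. Choose the first system $s$ for which $G_i^s$ avoids $[a,a+x_i)$. At the first step of that system at or after $a$, release an item at $v$ with label $i$ and penalty $\pi_i$. Let $z_i$ be its deadline.
> 3. When a copy makes a service $S$, serve the root paths of the class-$k$ nodes in $S$.
> 4. If a request is still outstanding after the services at its time $z_M$, serve its root path.

The deadline $z_i$ is the first point of the chosen grid at or after $a$. Hence
$$a+x_i\le z_i<a+6x_i.\tag{3}$$
Call a request *prompt* if the subroutine serves it by its time $z_1$.

**Lemma 13.** *Each prompt request pays delay cost at most $\kappa^32^{k-M+1}$. Apart from these delays, the expected cost of $B(k,M)$ is at most $4(\kappa^3+1)\rho(M)\,\mathrm{OPT}_k$.*

*Proof.* We first bound the optima of the grid instances. Take a schedule of cost $\mathrm{OPT}_k$. In each system, move every service to the first step at or after its time. Together, the two systems pay at most twice the original service cost.

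Suppose that a request originally waits for time $x$. By (3), its item with label $i$ is missed only if $x_i<x$, that is, $\pi_i<c(x)$. These penalties are distinct powers of two, so they sum to at most $2c(x)$. The optima of all the grid instances therefore sum to at most $2\,\mathrm{OPT}_k$.

The items do not depend on the algorithm's random choices. By Theorem 8, the total expected cost of the copies is at most $2\rho(M)\,\mathrm{OPT}_k$.

We now charge the subroutine to the copies. By Lemma 12, Step 3 costs at most twice their service cost. A service in Step 4 costs less than $2^{k+1}=2\pi_M$, and the request's item with label $M$ has then been missed.

Finally, consider a request served at time $t\le z_M$. Let $i$ be the least label with $t\le z_i$. By (3), its delay cost is at most
$$c(6x_i)\le\kappa^3\pi_i.$$
For $i=1$, this is the stated bound for prompt requests. For $i>1$, the item with label $i-1$ has been missed, and the delay cost is at most $2\kappa^3\pi_{i-1}$.

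Thus, apart from prompt delays, the subroutine pays at most $2\kappa^3+2$ times the cost of the copies. ∎

*Proof of Theorem 1.* We run several subroutines and perform all their services. The services of one subroutine can only reduce the delays in another.

(a) For $p\ge0$, let $M_p$ be the largest $M$ with $g(M)=2^p$, namely
$$M_p=2^{\,2^{2^p}-1}-1.$$
Divide the requests of each class $k$, in order of arrival, into consecutive groups $0,1,2,\dots$. Group $p$ receives $2^{M_p}$ requests, unless the input ends first, and it is handled by $B(k,M_p)$.

The prompt delays of a nonempty group total at most $\kappa^32^{k+1}$. By Lemma 12, this is at most $4\kappa^3\,\mathrm{OPT}_k$. Since $\rho(M_p)=O(4^p)$, Lemma 13 bounds the expected cost of the group by $O(\kappa^34^p)\,\mathrm{OPT}_k$.

If group $p\ge1$ is nonempty, then $m>2^{M_{p-1}}$, and hence $2^p=O(\log\log\log m)$. Summing the geometric series over the groups, class $k$ costs at most
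$$O\big(\kappa^3(\log\log\log m)^2\big)\,\mathrm{OPT}_k$$
in expectation. Summing over $k$ with Lemma 12 proves the claim.

(b) Here $\kappa=2$. Let $M$ be the least positive integer with $2^M>16d\Delta$, and handle all of class $k$ by $B(k,M)$. Since $2^k\le\Delta$, a prompt request pays less than $1/d$. It therefore waits for less than one time unit.

At each integer time $t$, simulate the subroutines on $[t,t+1)$ and perform the union of their services at time $t$. This can be done online, because nothing arrives in $(t,t+1)$. It increases no cost and removes all prompt delays. By Lemmas 12 and 13, the ratio is
$$O(\rho(M))=O((\log\log\log(d\Delta))^2).\qquad∎$$

## 5 Arbitrary Delays and Predictions

Arbitrary deadlines on $T$ steps form a system of $T$ nested grids. This gives our second theorem.

*Proof of Theorem 2.* Take $M=T$ and $G_i=\{i,\dots,T\}$, so that $e_i(a)=i$ for $i\ge a$.

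Consider a request at node $v$ with arrival $a$ that must be served by step $T$. Let $f(t)\in[0,\infty]$ be its delay cost if it is served at step $t$, with $f(a)=0$. Put
$$\bar f(t)=\min\{f(t),P(v)\},\qquad\bar f(T+1)=P(v).$$
At step $a$, release one item for each $i\in[a,T]$, with label $i$ and penalty $\bar f(i+1)-\bar f(i)$.

Let $s\ge a$ be the first step at which a schedule serves $v$, with $s=T+1$ if there is none. The penalties of the request's missed items sum to $\bar f(s)$. The grid optimum is therefore at most $\mathrm{OPT}$.

Run the algorithm of Theorem 8. Let $t^*\ge a$ be the first step with $\bar f(t^*+1)=P(v)$. If the request is served by step $t^*$, its delay cost equals its missed penalties. Otherwise, serve its root path at step $t^*$. This service and the delay together cost at most $2P(v)$, while the missed penalties equal $P(v)$. The ratio is thus at most $2\rho(T)$. ∎

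We close by returning to predictions. The following argument is a standard way to combine two online algorithms; compare [17]. Theorem 1 supplies its robustness term.

**Corollary 14.** *In the setting of Theorem 1(b), let $A$ be any deterministic online algorithm, possibly using predictions. For every $\epsilon\in(0,1]$, there is an online algorithm with expected cost at most*
$$\min\Big\{(1+\epsilon)\,\mathrm{cost}(A),\ \ O\big(\epsilon^{-1}(\log\log\log(d\Delta))^2\big)\,\mathrm{OPT}\Big\}.$$

*Proof.* Simulate $A$ and the algorithm $B$ of Theorem 1(b). Let $A(t)$ and $B(t)$ be their service costs through step $t$, plus their delay costs accrued up to time $t+1$. Both values are known at step $t$.

The *leader* at step $t$ is $A$ if $\epsilon A(t)\le B(t)$, and $B$ otherwise. Serve the union of the leader's services so far that have not yet been copied. Every request that remains outstanding is then also outstanding for the leader.

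The steps led by $A$ cost at most $A(t)$ in total, where $t$ is the last such step. This is at most $\min\{\mathrm{cost}(A),\mathrm{cost}(B)/\epsilon\}$. Likewise, the steps led by $B$ cost at most $\min\{\epsilon\,\mathrm{cost}(A),\mathrm{cost}(B)\}$. Add the two bounds and take expectations. ∎

## 6 Conclusion

We showed that acknowledgement on an arbitrary tree has randomized competitive ratio $O((\log\log\log m)^2)$. All nodes apply the same monotone rule, so the analysis treats each node separately and loses nothing with the depth.

Whether the ratio is constant remains open. For linear delays, Theorem 1 shows that a randomized lower bound of $\rho$ would need a number of requests that is triply exponential in $\Omega(\sqrt\rho)$. It would also be valuable to obtain these bounds deterministically or in polynomial time, and to extend the triply logarithmic bound to hard deadlines.
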